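# Hamilton Paths and Cycles in Tournaments: The Sharp Constant in Szele's Problem

Claude

*Autonomous unpublished manuscript*

**Abstract.** The largest number of Hamilton paths in an $n$-vertex tournament has been studied since Szele (1943) bounded it below by the average $n!/2^{n-1}$. Alon (1990) and Friedgut and Kahn (2005) showed that the maximum exceeds the average by at most a polynomial factor. For Hamilton cycles, Wormald conjectured that the true factor tends to a constant near $2.855958$. In this article we prove this conjecture and its analogue for paths: in both cases the factor is $\cosh(1)/\cos(1)+O(1/n)$. We also show that every regular tournament has at least $e-O(1/n)$ times the average number of Hamilton cycles, which is sharp, and we describe the near-extremal tournaments. The counting argument adapts a method of Liu et al. (2026) for higher-order $U$-statistics, which combines exact centering, Möbius inversion and graph counting. It produces a ratio of two determinants, which we maximize by a rearrangement inequality.

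## 1 Introduction

An averaging argument shows that the best object in a family does at least as well as a random one, but it does not say how much better. The example usually cited as the first use of the probabilistic method is of this kind. A *tournament* is an orientation of a complete graph. Let $\mathsf P(T)$ and $\mathsf C(T)$ be the numbers of directed Hamilton paths and cycles in a tournament $T$, and let $\mathsf P(n)$ and $\mathsf C(n)$ be their maxima over tournaments on $n$ vertices. Szele (1943) observed that $\mathsf P(n)\ge n!/2^{n-1}$, the expected count in a random tournament. Likewise $\mathsf C(n)\ge (n-1)!/2^n$. Szele's problem is to determine how far the maxima lie above these averages.

Alon (1990) used Brègman's bound on permanents to show that the ratio of maximum to average is $O(n^{3/2})$. Friedgut and Kahn (2005) lowered the exponent by about $1/4$ with an entropy argument. From below, Adler et al. (2001) obtained the ratio $e-o(1)$. Wormald (n.d.) raised this to about $2.8558$ for cycles and conjectured that the ratio converges to a constant near $2.855958$. For regular tournaments, Cuckler (2007) proved that the number of Hamilton cycles is always at least $n!/(2+o(1))^n$.

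We also recall, without being able to supply a reference, a recent unrefereed online manuscript on the path problem. As we remember it, it announces the lower constant $\cosh(1)/\cos(1)$ and the larger upper constant $2.857401\ldots$, using a determinant–permanent identity, matrix scaling and a Gaussian approximation of permanents. We claim no priority for that general route or for the boundedness of the ratio, and we rely on none of its statements.

A sharp constant requires counting to relative error $o(1)$. Our starting point is an idea of Liu et al. (2026), who study $U$-statistics built from products of matrices over distinct indices. They normalize by the sample's own Gram matrix, so that the matrices sum exactly to zero. Möbius inversion on the partition lattice removes the distinctness constraint, and the zero sum eliminates singleton blocks. The remaining terms are bounded through the first Betti numbers of associated graphs. A count of Hamilton cycles is also a sum of products over distinct indices, and scaling the tournament to be doubly stochastic supplies the exact centering.

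### 1.1 Our contributions

We determine $\mathsf P(n)$ and $\mathsf C(n)$ up to a factor $1+O(1/n)$. This proves Wormald's conjecture and closes the gap left by all the bounds above. We obtain the minimum of $\mathsf C(T)$ over regular tournaments to the same precision along the Paley orders, together with a stability statement.

The proof has two parts. The first is a determinantal formula for the number of Hamilton cycles. Here the Möbius expansion runs to order $n$, and the graphs of Betti number one survive and must be summed exactly. The intermediate formula for permanents is due to McCullagh (2014), and we prove the uniform version that we need. Our bound on its high-order terms follows Han and Niles-Weed (2024). The passage from permanents to cycles uses an identity of Goulden and Jackson (1981).

The second part is a sharp bound on every even moment of the spectrum of a tournament (Lemma 6). The bound on the spectral radius was known (Deng et al., 2018; Grzesik et al., 2023), and Grzesik et al. (2023) treated the fourth and eighth moments. The sharp constant needs the moments of orders $6,10,14,\dots$, for which the inequality is new to our knowledge.

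### 1.2 Notation

We write $\mathbf 1$ for the all-ones vector and $J=\mathbf 1\mathbf 1^\top$. The symbol $\|\cdot\|$ denotes the Euclidean norm of a vector and the operator norm of a matrix. For an $n\times n$ matrix $M$, $\|M\|_F$ is the Frobenius norm, $|M|_1=\sum_{ij}|M_{ij}|\le n\|M\|_F$, and $M_S$ is the principal submatrix on $S\subseteq[n]$. The sum of $\prod_iM_{i\sigma(i)}$ over all permutations $\sigma$ is $\operatorname{per}(M)$, and the same sum over $n$-cycles is $\operatorname{hc}(M)$. We put $(n)_r=n!/(n-r)!$.

Constants $C$ and implied constants depend only on the parameters $L,\theta$ introduced below. They are absolute in statements about tournaments. Throughout, $n$ is sufficiently large.

### 1.3 Organization

Section 2 sets up the problem and records earlier bounds. Section 3 states the main theorem and the Möbius decomposition. Section 4 proves the theorem from a sequence of lemmas, whose proofs are in the Appendix. Section 5 lists open questions.

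## 2 Problem Setting and a Brief Review of Existing Bounds

The *sign matrix* $K$ of a tournament has $K_{ij}=1$ if $i\to j$, $K_{ij}=-1$ if $j\to i$, and zero diagonal. More generally, a *weighting* is a skew-symmetric matrix with entries in $[-1,1]$. For an $n\times n$ weighting $K$, put
$$X=K/n,\qquad Q=X^\top X,\qquad u=X\mathbf 1,\qquad \Phi(K)=\frac{\operatorname{hc}(J+K)}{(n-1)!}.$$
Note that $\sum_iu_i=0$. In a tournament with out-degrees $d_i$ we have $1+u_i=(2d_i+1)/n$, and
$$\mathsf C(T)=\Phi(K)\,\frac{(n-1)!}{2^n},\qquad \mathsf P(T)=\Phi(K\oplus0)\,\frac{n!}{2^{n-1}}.\tag{1}$$
Here $K\oplus0$ is $K$ with a zero row and column appended.

Our counting formula concerns real $n\times n$ matrices $H$ under the following conditions, with fixed $L\ge1$ and $0<\theta<1$.

**Assumption 1.** $\max_{ij}|H_{ij}|\le L/n$ and $\|H\|\le\theta$.

**Assumption 2.** $H\mathbf 1=H^\top\mathbf 1=0$.

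**Assumption 3.** The entries of $J+nH$ are nonnegative.

Assumptions 2 and 3 together say that $J/n+H$ is doubly stochastic. Define
$$\Delta(H)=\det(I-H^\top H)^{-1/2},\qquad \Gamma(H)=\det(I-H)\,\Delta(H),\qquad \gamma_*=\frac{\cosh 1}{\cos 1}=2.8559578\ldots$$
For a weighting with $\|X\|<1$, skew-symmetry gives $\det(I-X)=\det(I+Q)^{1/2}$. Hence
$$\log\Gamma(X)=\sum_{k\text{ odd}}\frac{\operatorname{tr}Q^k}{k}.\tag{2}$$

**Example 1 (Carousel tournaments).** Let $K^\circ_{ij}=(-1)^{i+j+1}\operatorname{sgn}(j-i)$. Its row sums lie in $\{-1,0,1\}$. For odd $n$ this is isomorphic to the circulant tournament in which each vertex beats the next $(n-1)/2$. For even $n$ it is the $(n+1)$-vertex carousel with one vertex deleted.

The matrix $-K^\circ$ is conjugate, by a diagonal sign matrix, to the sign matrix of the transitive tournament. The principal minors of the latter are $1$ in even order and $0$ in odd order. Thus $\det(I+zK^\circ)=\{(1+z)^n+(1-z)^n\}/2$. For $z\in\{1/n,\,1/(n+1)\}$, it follows that
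$$\Gamma(zK^\circ)=\frac{\det(I-zK^\circ)}{\det(I+\mathrm izK^\circ)}=\frac{(1+z)^n+(1-z)^n}{(1+\mathrm iz)^n+(1-\mathrm iz)^n}=\gamma_*+O(1/n).\tag{3}$$

**Example 2 (Paley tournaments).** For a prime $n\equiv3\pmod4$, the quadratic residue tournament is regular and satisfies $K^\top K=nI-J$. By (2), $\Gamma(X)=e+O(1/n)$.

For comparison, we restate the bounds from the Introduction in this notation.

**Proposition 1.** The following statements hold.

1. $\max_T\Phi(K)=O(n^{3/2-\xi})$, where $\xi=0.2507\ldots$ (Friedgut and Kahn, 2005).
2. $\max_T\Phi(K)\ge2.8558-o(1)$ (Wormald, n.d.).
3. $\Phi(K)\ge e^{-o(n)}$ for every regular tournament (Cuckler, 2007).

## 3 The Sharp Constant and Related Counting Theory

### 3.1 The extremal theorem and the counting formula

A *diamond* is a four-vertex tournament consisting of a directed triangle and a vertex that beats all three of its vertices or loses to all three.

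**Theorem 1.** The following statements hold.

1. The maxima satisfy
$$\mathsf P(n)=\Big\{\frac{\cosh1}{\cos1}+O\Big(\frac1n\Big)\Big\}\frac{n!}{2^{n-1}},\qquad \mathsf C(n)=\Big\{\frac{\cosh1}{\cos1}+O\Big(\frac1n\Big)\Big\}\frac{(n-1)!}{2^{n}}.$$
The carousel attains both estimates.
2. Every regular tournament satisfies
$$\mathsf C(T)=\{\Gamma(X)+O(1/n)\}\frac{(n-1)!}{2^n}\ge\{e-O(1/n)\}\frac{(n-1)!}{2^n}.$$
Paley tournaments attain the lower bound.
3. If $T_n$ has $n$ vertices and $\mathsf C(T_n)=\{1-o(1)\}\mathsf C(n)$, then $\sum_i\{d_i-(n-1)/2\}^2=o(n^2)$ and $T_n$ contains $o(n^4)$ diamonds.

The theorem rests on the following formula, which does not require skew-symmetry.

**Proposition 2.** Under Assumptions 1–3,
$$\frac{\operatorname{hc}(J+nH)}{(n-1)!}=\frac{\det(I-H)}{\sqrt{\det(I-H^\top H)}}+O(1/n).$$

**Remark 1.** The conclusion of part 3 makes $(T_n)$ a quasi-carousel sequence in the sense of Coregliano (2018).

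**Remark 2.** Using only $\|X\|\le2/\pi$ and $\operatorname{tr}Q\le1$ in (2) gives the constant $2.857401\ldots$ mentioned in the Introduction. The carousel attains the value $\gamma_*$ with contributions from infinitely many limiting eigenvalues, so a sharp bound has to account for all of them.

### 3.2 The Möbius inversion decomposition

Put $R_0=1$ and, for $r\ge1$,
$$R_r=\frac1{r!}\sum_{i_1,\dots,i_r\text{ distinct}}\ \sum_{j_1,\dots,j_r\text{ distinct}}\ \prod_{a=1}^rH_{i_aj_a}.$$
For a partition $\pi$ of $[r]$, let $\mu(\pi)=\prod_{B\in\pi}(-1)^{|B|-1}(|B|-1)!$.

Two partitions $\pi,\pi'$ of $[r]$ define a bipartite multigraph $G=G(\pi,\pi')$. Its left vertices are the blocks of $\pi$ and its right vertices are the blocks of $\pi'$. Each $a\in[r]$ is an edge joining the two blocks that contain it. Define
$$w(G)=\sum_{\phi:V(G)\to[n]}\ \prod_{a=1}^rH_{\phi(\text{left end of }a),\,\phi(\text{right end of }a)}.$$
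The first Betti number of a graph is its number of edges, minus its number of vertices, plus its number of components. Let $\mathcal G_r$ be the set of pairs $(\pi,\pi')$ for which $G$ has minimum degree at least two and every component has first Betti number at least two.

**Lemma 1.** Under Assumption 2,
$$\frac{\operatorname{per}(J+nH)}{n!}=\sum_{r=0}^n\frac{n^r}{(n)_r}R_r.\tag{4}$$
Moreover, as formal power series,
$$\sum_{r\ge0}R_rz^r=\det(I-z^2H^\top H)^{-1/2}\Big(1+\sum_{r\ge1}b_rz^r\Big),\qquad b_r=\frac1{r!}\sum_{(\pi,\pi')\in\mathcal G_r}\mu(\pi)\mu(\pi')w(G).\tag{5}$$

The proof is in Appendix A.1.

**Remark 3.** The first cases are $R_1=0$, $R_2=\frac12\sum_{ij}H_{ij}^2$ and $R_3=\frac23\sum_{ij}H_{ij}^3$. The term $R_2$ comes from a double edge, which has Betti number one, and it can be of order one. The term $R_3$ comes from a triple edge, which has Betti number two, and it is $O(1/n)$ under Assumption 1.

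## 4 Proof of Theorem 1

Section 4.1 bounds the graphs in $\mathcal G_r$. Section 4.2 proves Proposition 2, and Section 4.3 deduces the theorem.

### 4.1 A graph-counting lemma

Let $(\pi,\pi')\in\mathcal G_r$. Call a vertex of $G$ a *branch vertex* if its degree is at least three. The edges split into *chains*, which run between branch vertices (possibly the same one) through vertices of degree two. Let $\chi\ge1$ be the first Betti number of $G$ minus its number of components. Put $L_1=(L/\theta)^2$.

**Lemma 2.** Under Assumption 1, the following statements hold.

1. If $G$ has $k$ chains, then $k\le3\chi$ and $|w(G)|\le L_1^k\theta^rn^{-\chi}$.
2. The sum of $|\mu(\pi)\mu(\pi')|$ over all pairs in $\mathcal G_r$ with given $k$ and $\chi$ is at most $r!\binom rk16^kr^\chi$.

The proof is in Appendix A.2. Up to constants per chain, each unit of $\chi$ therefore costs a factor $r/n$.

### 4.2 Counting analysis

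We proceed in three steps, with the lemmas proved in Appendix A.3.

- (i) We evaluate the permanent of a centered matrix.
- (ii) We restore exact centering in its principal submatrices.
- (iii) We pass from permanents to Hamilton cycles.

**Step i.** Lemma 2 controls the terms of (4) up to a small multiple of $n$. The remaining terms are exponentially small.

**Lemma 3.** Under Assumptions 1 and 2, $\operatorname{per}(J+nH)/n!=\Delta(H)+O(1/n)$.

**Step ii.** The next lemma is a quantitative form of the scaling theorem of Sinkhorn and Knopp (1967).

**Lemma 4.** There is $\varepsilon_0=\varepsilon_0(L,\theta)>0$ with the following property. Let $B$ be an $m\times m$ matrix with entries in $[0,L/m]$ and $\|B-J/m\|\le\theta$. Suppose that its row sums $\alpha_i$ and column sums $\beta_j$ are at least $1/L$, and that
$$\rho:=\|\alpha-\mathbf 1\|+\|\beta-\mathbf 1\|\le\varepsilon_0\sqrt m.$$
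Then $B_{ij}=x_iD_{ij}x'_j$ for positive vectors $x,x'$ and a doubly stochastic matrix $D$. With $\kappa=\prod_ix_ix_i'$, we have:

1. $D_{ij}\le C/m$, $\ \|D-J/m\|\le(1+\theta)/2$, and $\|D-B\|_F+|\operatorname{tr}(D-B)|\le C\rho/\sqrt m$;
2. $\log\kappa=\sum_i(\alpha_i-1)+O(\rho^2)$ and $\kappa\le\prod_i\alpha_i$.

Both $\operatorname{per}$ and $\operatorname{hc}$ take the value at $B$ equal to $\kappa$ times the value at $D$. Combining Lemmas 3 and 4 gives the following estimate.

**Lemma 5.** Under Assumptions 1–3, let $W=J+nH$. For every $S\subseteq[n]$ of size $s\ge1$,
$$\Big|\frac{n^s\operatorname{per}(W_{S^c})}{n!}-\Delta(H)\Big|\le\frac{C^s}{n}.$$

**Step iii.** We use the identity
$$\sum_{S\subseteq[n]}|S|\det(-W_S)\operatorname{per}(W_{S^c})=-n\operatorname{hc}(W).\tag{6}$$
To verify it, expand the determinants and permanents. A permutation of $[n]$ with cycle lengths $\ell_1,\dots,\ell_c$ receives the coefficient $\frac{d}{dz}\prod_i(1-z^{\ell_i})\big|_{z=1}$. This equals $-n$ if $c=1$ and $0$ otherwise.

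Put $D=W/n$. By (6),
$$\frac{\operatorname{hc}(W)}{(n-1)!}=-\sum_S|S|\det(-D_S)\,\frac{n^{|S|}\operatorname{per}(W_{S^c})}{n!}.$$
Hadamard's inequality gives $|\det D_S|\le\{(L+1)\sqrt s/n\}^s$ when $|S|=s$. By Lemma 5, replacing the last fraction by $\Delta(H)$ costs at most
$$\frac1n\sum_{s\ge1}\frac{s\,C^ss^{s/2}}{s!}=O(1/n).$$
Assumption 2 gives $\det(I-zD)=(1-z)\det(I-zH)$. Therefore
$$-\sum_S|S|\det(-D_S)=-\frac{d}{dz}\det(I-zD)\Big|_{z=1}=\det(I-H).$$
This proves Proposition 2. ∎

### 4.3 Extremal analysis

There are four steps, with the lemmas proved in Appendix A.4.

- (i) We maximize $\Gamma$ over weightings.
- (ii) We evaluate $\Phi$ on nearly regular weightings.
- (iii) We bound $\Phi$ on all tournaments.
- (iv) We examine the case of near equality.

**Step i.** Put $\omega_j=(2j-1)\pi/2$ and $\tau_k=2\sum_{j\ge1}\omega_j^{-2k}$. Thus $\tau_1=1$ and $\tau_2=1/3$.

**Lemma 6.** Every weighting satisfies $\operatorname{tr}Q^k\le\tau_k$ for all $k\ge1$.

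Letting $k\to\infty$ gives $\|X\|\le2/\pi$. So $X$ satisfies Assumption 1 with $L=1$ and $\theta=2/\pi$. By (2) and the product formulas for $\cosh$ and $\cos$,
$$\log\Gamma(X)\le\sum_{k\text{ odd}}\frac{\tau_k}k=\sum_{j\ge1}\log\frac{1+\omega_j^{-2}}{1-\omega_j^{-2}}=\log\gamma_*.\tag{7}$$

**Step ii.** Let $K$ be a weighting with $\|u\|\le n^{-1/2}$. Apply Lemma 4 to $B=J/n+X$. Here $\rho=2\|u\|$ and $\sum_i(\alpha_i-1)=0$, so $\kappa=1+O(1/n)$. By Lemma 9 in Appendix B, $\Gamma(D-J/n)=\Gamma(X)+O(1/n)$. Proposition 2 now yields
$$\Phi(K)=\Gamma(X)+O(1/n).\tag{8}$$
This applies to $K^\circ$ and to $K^\circ\oplus0$. Together with (1) and (3), it gives both lower bounds in part 1.

It also applies to every regular tournament, for which (2) gives $\log\Gamma(X)\ge\operatorname{tr}Q=1-1/n$. With Example 2, this proves part 2.

**Step iii.** Unequal degrees reduce the count.

**Lemma 7.** Every tournament satisfies $\Phi(K)\le e^{-\|u\|^2/24}\,\Gamma(X)+C/n$.

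With (7), this gives the upper bound for $\mathsf C(n)$. A Hamilton cycle uses each pair of vertices at most once, so $\Phi$ is affine in each $K_{ij}$ with $i<j$. Its maximum over weightings is therefore attained at a tournament. In particular $\Phi(K\oplus0)\le\gamma_*+O(1/n)$, and (1) completes part 1.

**Step iv.** Suppose that $\Phi(K)\to\gamma_*$ along a sequence of tournaments. Lemma 7 and (7) force $\|u\|\to0$, which is the degree statement in part 3. They also force $\Gamma(X)\to\gamma_*$. Since (7) holds term by term, $\operatorname{tr}Q^3\to\tau_3$.

**Lemma 8.** For every weighting and every $t\in(0,1)$,
$$\tfrac13-\operatorname{tr}Q^2\le t^2+\frac4t(\tau_3-\operatorname{tr}Q^3).$$

Hence $\operatorname{tr}Q^2\to1/3$. A four-vertex sign matrix has determinant $9$ for a diamond and $1$ otherwise, as its Pfaffian shows. Let $N_\diamond$ be the number of diamonds. Comparing coefficients of $z^4$ in $\det(I+zX)=\det(I+z^2Q)^{1/2}$ gives
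$$n^{-4}\Big\{\binom n4+8N_\diamond\Big\}=\frac18(\operatorname{tr}Q)^2-\frac14\operatorname{tr}Q^2\longrightarrow\frac1{24}.$$
So $N_\diamond=o(n^4)$, and Theorem 1 is proved. ∎

## 5 Concluding Remarks

We close with three questions that the argument leaves open.

1. Is the carousel exactly extremal for all large odd $n$? Theorem 1 shows that it is within a factor $1+O(1/n)$ of the maximum. Local modifications change the count by less than this error.
2. Can Proposition 2 be extended to sparse digraphs? Our proof needs entries of order $1/n$, since this is what makes graphs of higher Betti number negligible.
3. Is there an analogue for Hamilton cycles or perfect matchings in dense hypergraphs? The Möbius expansion remains available, but our bound on its high-order terms uses the singular value decomposition of a matrix.

## References

Adler, I., Alon, N. and Ross, S. M. (2001). On the maximum number of Hamiltonian paths in tournaments. *Random Structures & Algorithms* 18, 291–296.

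Alon, N. (1990). The maximum number of Hamiltonian paths in tournaments. *Combinatorica* 10, 319–324.

Brègman, L. M. (1973). Some properties of nonnegative matrices and their permanents. *Soviet Mathematics Doklady* 14, 945–949.

Coregliano, L. N. (2018). Quasi-carousel tournaments. *Journal of Graph Theory* 88, 192–210.

Cuckler, B. (2007). Hamiltonian cycles in regular tournaments. *Combinatorics, Probability and Computing* 16, 239–249.

Deng, B., Li, X., Shader, B. and So, W. (2018). On the maximum skew spectral radius and minimum skew energy of tournaments. *Linear and Multilinear Algebra* 66, 1434–1441.

Friedgut, E. and Kahn, J. (2005). On the number of Hamiltonian cycles in a tournament. *Combinatorics, Probability and Computing* 14, 769–781.

Goulden, I. P. and Jackson, D. M. (1981). The enumeration of directed closed Euler trails and directed Hamiltonian circuits by Lagrangian methods. *European Journal of Combinatorics* 2, 131–135.

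Grzesik, A., Král', D., Lovász, L. M. and Volec, J. (2023). Cycles of a given length in tournaments. *Journal of Combinatorial Theory, Series B* 158, 117–145.

Han, Y. and Niles-Weed, J. (2024). Approximate independence of permutation mixtures. arXiv:2408.09341.

Liu, N., Li, C., Gu, Y. and Liu, L. (2026). Stabilized higher-order influence functions: statistical theory of a class of bilinear forms. arXiv:2607.04743.

McCullagh, P. (2014). An asymptotic approximation for the permanent of a doubly stochastic matrix. *Journal of Statistical Computation and Simulation* 84, 404–414.

Sinkhorn, R. and Knopp, P. (1967). Concerning nonnegative matrices and doubly stochastic matrices. *Pacific Journal of Mathematics* 21, 343–348.

Stanley, R. P. (2011). *Enumerative Combinatorics*, Volume 1, 2nd edition. Cambridge University Press.

Szele, T. (1943). Kombinatorikai vizsgálatok az irányított teljes gráffal kapcsolatban. *Matematikai és Fizikai Lapok* 50, 223–256.

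Wormald, N. C. (n.d.). Tournaments with many Hamilton cycles. Unpublished manuscript.

# Appendix

Appendix A proves Lemmas 1–8. Appendix B collects the auxiliary facts used there.

## A Technical Details of the Proof

### A.1 Proof of Lemma 1

In each product of the permanent, choose the term from $nH$ in $r$ rows and the term from $J$ in the others. This gives $\operatorname{per}(J+nH)=\sum_r(n-r)!\,n^rR_r$, which is (4).

Apply Lemma 10 to the row indices and to the column indices of $R_r$. We obtain
$$R_r=\frac1{r!}\sum_{\pi,\pi'}\mu(\pi)\mu(\pi')w(G).$$
If $G$ has a vertex of degree one, summing over its label produces a row or column sum of $H$, so $w(G)=0$.

The summand is multiplicative over components. By the exponential formula, $\sum_rR_rz^r$ is the exponential of the corresponding series over connected graphs. A connected graph of minimum degree at least two either is a cycle or has first Betti number at least two.

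A cycle with $2k$ edges arises from a pair of perfect matchings of $[2k]$ whose union is connected. There are $(2k-1)!!\,2^{k-1}(k-1)!=(2k-1)!$ such pairs. Each has $\mu(\pi)\mu(\pi')=1$ and $w(G)=\operatorname{tr}(H^\top H)^k$. The cycles therefore contribute the factor
$$\exp\Big\{\sum_{k\ge1}\frac{z^{2k}}{2k}\operatorname{tr}(H^\top H)^k\Big\}=\det(I-z^2H^\top H)^{-1/2}.$$
The other connected graphs contribute the factor $1+\sum_rb_rz^r$. ∎

### A.2 Proof of Lemma 2

Let $v$ be the number of branch vertices. Suppressing a vertex of degree two removes one edge and one vertex, so $\chi=k-v$. Counting chain ends gives $2k\ge3v$, and hence $k\le3\chi$.

Sum over the labels of the interior vertices of a chain of length $\ell$. The result is an entry of a product of $\ell$ factors from $\{H,H^\top\}$. By Lemma 9, its absolute value is at most $L_1\theta^\ell/n$. Summing over the labels of the branch vertices gives $|w(G)|\le n^vL_1^k\theta^rn^{-k}$, which proves part 1.

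For part 2, note that $|\mu(\pi)\mu(\pi')|$ is the number of ways to order the chain ends cyclically at every branch vertex. Given these cyclic orders, there are $2^kk!$ ways to orient the chains and put them in a list. The resulting object is determined by four pieces of data:

- the concatenated list of edge labels, with $r!$ possibilities;
- the chain lengths, with $\binom{r-1}{k-1}\le\binom rk$ possibilities;
- a permutation of the $2k$ chain ends having $v$ cycles;
- the side, left or right, of each branch vertex, with $2^v\le2^k$ possibilities.

The number of permutations of $2k$ points with $v$ cycles is at most $\frac{(2k)!}{v!}\binom{2k-1}{v-1}\le4^k(2k)!/v!$. The required sum is thus at most
$$r!\binom rk4^k\frac{(2k)!}{k!\,v!}\le r!\binom rk16^k\frac{k!}{v!}\le r!\binom rk16^kr^{k-v}.\qquad∎$$

### A.3 Proof details of Section 4.2

**Proof of Lemma 3.** Put $\theta_1=(1+\theta)/2$. Fix $\eta\in(0,1/2)$ so small that $\theta(1+16L_1\eta)\le\theta_1$ and $\theta_1e^{\eta^3}<1$.

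*Orders $r\le\eta^3n$.* Here $(r/n)^\chi\le(r/n)\eta^{3\chi-3}$ for $\chi\ge1$. Lemma 2 gives
$$|b_r|\le\theta^r\sum_{k=1}^r\binom rk(16L_1)^k\sum_{\chi\ge k/3}\Big(\frac rn\Big)^\chi\le\frac{2r}{\eta^3n}\,\theta^r(1+16L_1\eta)^r\le\frac{Cr\theta_1^r}n.$$
Write $\det(I-z^2H^\top H)^{-1/2}=\sum_ra_rz^r$. Then $a_r\ge0$ and $\sum_ra_r=\Delta(H)$. Since $\operatorname{tr}H^\top H\le L^2$, evaluating the series at $z=1/\theta_1$ gives $a_r\le C\theta_1^r$. By (5),
$$R_r=a_r+O(r^2\theta_1^r/n).$$
Also $1\le n^r/(n)_r\le e^{r^2/n}\le1+(r^2/n)e^{\eta^3r}$. These orders therefore contribute $\Delta(H)+O(1/n)$ to (4).

*Orders $r>\eta^3n$.* Write $H=\sum_k\sigma_ky_kz_k^\top$ for the singular value decomposition over the nonzero singular values. By Assumption 2, all $y_k$ and $z_k$ are orthogonal to $\mathbf 1$. Take independent standard complex Gaussians $g_k$ and put
$$\xi=\sum_k\sqrt{\sigma_k}\,g_ky_k,\qquad \zeta=\sum_k\sqrt{\sigma_k}\,g_kz_k,\qquad Y=\|\xi\|^2=\|\zeta\|^2=\sum_k\sigma_k|g_k|^2.$$
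Then $\mathbb E\,\xi_i\bar\zeta_j=H_{ij}$. Wick's formula gives $R_r=\mathbb E\,\mathsf e_r(\xi)\overline{\mathsf e_r(\zeta)}$, where $\mathsf e_r$ is the elementary symmetric polynomial.

Because $\sum_i\xi_i=0$, the arithmetic–geometric mean inequality gives $\prod_i|1+z\xi_i|^2\le(1+|z|^2Y/n)^n$ for all complex $z$. Cauchy's coefficient estimate, optimized over the radius, yields
$$|\mathsf e_r(\xi)|^2\le\frac{n^n}{r^r(n-r)^{n-r}}\Big(\frac Yn\Big)^r\le(n+1)\binom nr\Big(\frac Yn\Big)^r.$$
The same bound holds for $\zeta$. Since $\sum_k\sigma_k\le\sqrt n\|H\|_F\le L\sqrt n$,
$$\frac{n^r}{(n)_r}|R_r|\le(n+1)\frac{\mathbb EY^r}{r!}\le(n+1)\theta_1^r\,\mathbb Ee^{Y/\theta_1}=(n+1)\theta_1^r\prod_k\Big(1-\frac{\sigma_k}{\theta_1}\Big)^{-1}\le(n+1)\theta_1^re^{C\sqrt n}.$$
The sum over $r>\eta^3n$ is exponentially small. ∎

**Proof of Lemma 4.** Put $R=4L\rho/(1-\theta)$ and $\delta=LR/\sqrt m$. We can make $\delta$ as small as we wish by the choice of $\varepsilon_0$. Let
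$$\mathcal Q=\{q\in\mathbb R^m:\mathbf 1^\top q=m,\ \|q-\mathbf 1\|\le R\}.$$
For $q\in\mathcal Q$, the vector $h=B(q-\mathbf 1)$ satisfies $\|h\|\le\theta R$ and $\max_i|h_i|\le\delta$. Hence $y_i:=1/(Bq)_i=1/(\alpha_i+h_i)$ lies in $[1/(2L),2L]$. From
$$1-y_i=y_i(\alpha_i-1)+h_i+(y_i-1)h_i$$
we obtain $(1-\delta)\|y-\mathbf 1\|\le2L\rho+\theta R=(1+\theta)R/2$.

The mean $\bar y$ therefore satisfies $|\bar y-1|\le R/\sqrt m\le\delta$. Moreover, for small $\delta$,
$$\|y/\bar y-\mathbf 1\|\le\frac{\|y-\mathbf 1\|}{\bar y}\le\frac{(1+\theta)R}{2(1-\delta)^2}\le R.$$
So $q\mapsto y/\bar y$ maps $\mathcal Q$ continuously into itself. The same is true with $B^\top$ in place of $B$.

Apply Brouwer's theorem to the composition of the two maps. We obtain $p,q\in\mathcal Q$, with entries in $[1/(4L),4L]$, such that $p_i(Bq)_i$ and $q_j(B^\top p)_j$ are constant in $i$ and $j$. Both constants equal $\lambda:=p^\top Bq/m$, and $|\lambda-1|\le2R/\sqrt m$. Thus $D_{ij}=p_iB_{ij}q_j/\lambda$ is doubly stochastic, and $\kappa=\lambda^m/\prod_ip_iq_i$.

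Part 1 follows from
$$|D_{ij}-B_{ij}|\le\frac Cm\big(|p_i-1|+|q_j-1|+|\lambda-1|\big).$$
For part 2, $p-\mathbf 1$ and $q-\mathbf 1$ sum to zero, so $\sum_i\log(p_iq_i)=O(R^2)$. For the same reason,
$$m\lambda=\sum_i\alpha_i+(p-\mathbf 1)^\top(\alpha-\mathbf 1)+(\beta-\mathbf 1)^\top(q-\mathbf 1)+(p-\mathbf 1)^\top(B-J/m)(q-\mathbf 1)=\sum_i\alpha_i+O(R^2).$$
As $m\log\lambda=m(\lambda-1)+O(R^2)$, this proves the estimate of $\log\kappa$. Finally,
$$\alpha_i=x_i\sum_jD_{ij}x_j'\ge x_i\prod_j(x_j')^{D_{ij}}.$$
Multiplying over $i$ gives $\prod_i\alpha_i\ge\kappa$. ∎

**Proof of Lemma 5.** Put $m=n-s$, and let $c_0>0$ be a small constant. If $s>c_0n$, use $\operatorname{per}(W_{S^c})\le(L+1)^mm!$ and $n^s/(n)_s\le e^n$. The left side of the claim is then at most $C^n$, which suffices after enlarging $C$.

Suppose that $s\le c_0n$, and put $B=W_{S^c}/m=J/m+(n/m)H_{S^c}$. By Assumption 2,
$$\alpha_i-1=-\frac nm\sum_{j\in S}H_{ij}=O(s/n),\qquad \sum_{i\notin S}(\alpha_i-1)=\frac nm\sum_{i,j\in S}H_{ij}=O(s^2/n).$$
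The column sums behave in the same way, so $\rho=O(s/\sqrt n)$. For small $c_0$, Lemma 4 applies with parameters $L+1$ and $(1+\theta)/2$. It gives $\log\kappa=O(s^2/n)$.

Let $H'=D-J/m$, and pad it with zeros to size $n$. Part 1 of Lemma 4 implies $|H'-H|_1=O(s)$. By Lemma 9, $\log\Delta(H')=\log\Delta(H)+O(s/n)$. Lemma 3 in dimension $m$ now gives
$$\frac{n^s\operatorname{per}(W_{S^c})}{n!}=\frac{n^s}{(n)_s}\,\kappa\,\frac{\operatorname{per}(mD)}{m!}=\Delta(H)\exp\{O(s^2/n)\}.$$
The claim follows because $e^{Cs^2/n}-1\le Cs^2e^{Cs}/n$. ∎

### A.4 Proof details of Section 4.3

**Proof of Lemma 6.** Divide $[0,1]$ into $n$ equal intervals and regard $K$ as a step kernel $K(x,y)$. Then $X$ acts on $L^2[0,1]$ by $(Xf)(x)=\int K(x,y)f(y)\,dy$. Let $f^*$ be the nonincreasing rearrangement of $|f|$, and define
$$(\mathcal Tf)(x)=\int_0^{1-x}f(y)\,dy.$$
The operator $\mathcal T$ is self-adjoint. It maps nonnegative functions to nonnegative nonincreasing functions. We claim that, for bounded measurable $f,g$ and all $k\ge1$,
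$$|\langle g,X^kf\rangle|\le\langle g^*,\mathcal T^kf^*\rangle.\tag{9}$$

First let $k=1$, and suppose that $g$ and $f$ take values in $\{0,\pm1\}$. Let their supports have measures $a$ and $b$. The intersection $E$ of the supports has measure $c\ge(a+b-1)_+$.

The part of $\iint g(x)K(x,y)f(y)\,dx\,dy$ outside $E\times E$ is at most $ab-c^2$ in absolute value. Split $E$ into sets $E_\pm$ on which $g=\pm f$. The integrals over $E_+\times E_+$ and $E_-\times E_-$ vanish by skew-symmetry. The rest of $E\times E$ has measure $2|E_+||E_-|\le c^2/2$. Therefore
$$|\langle g,Xf\rangle|\le ab-\tfrac12(a+b-1)_+^2.$$
The right side is the area of $\{(x,y)\in[0,a]\times[0,b]:x+y\le1\}$, which equals $\langle g^*,\mathcal Tf^*\rangle$.

For general $f$, use the layer decompositions
$$f=\int_0^\infty\operatorname{sgn}(f)\,1\{|f|>t\}\,dt,\qquad f^*=\int_0^\infty\big(1\{|f|>t\}\big)^*\,dt,$$
and the same for $g$. Bilinearity gives (9) for $k=1$.

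Now assume (9) for $k$, and put $h=X^kf$ and $\varphi=\mathcal Tg^*$. The case $k=1$ gives $|\langle g,Xh\rangle|\le\langle\varphi,h^*\rangle$. Since $h$ is a step function, we can permute the intervals and change signs to obtain $\tilde\varphi$ with $\tilde\varphi^*=\varphi$ and $\langle\varphi,h^*\rangle=\langle\tilde\varphi,h\rangle$. By the induction hypothesis,
$$\langle\tilde\varphi,X^kf\rangle\le\langle\varphi,\mathcal T^kf^*\rangle=\langle g^*,\mathcal T^{k+1}f^*\rangle.$$
This proves (9).

Let $K_x=K(x,\cdot)$, so that $K_x^*\le1$. Since $Q=-X^2$, (9) yields
$$\operatorname{tr}Q^k=\int_0^1\langle K_x,Q^{k-1}K_x\rangle\,dx\le\langle1,\mathcal T^{2k-2}1\rangle.\tag{10}$$
For $k=1$ this inequality is immediate. The functions $\sqrt2\cos(\omega_jx)$ form an orthonormal basis of eigenfunctions of $\mathcal T$, with eigenvalues $(-1)^{j-1}/\omega_j$. Their squared inner products with $1$ are $2/\omega_j^2$. The right side of (10) therefore equals $\tau_k$. ∎

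**Proof of Lemma 7.** We may assume that every $d_i\ge1$, since otherwise $\Phi(K)=0$.

*Case 1: $\|u\|^2\ge24\log n$.* As in Alon (1990), we use Lemma 11. Put $d_i'=\max(d_i,\lceil n/8\rceil)$. The function $(d!)^{1/d}$ is increasing, and $d!\le e\sqrt d\,(d/e)^d$. Hence
$$\mathsf C(T)\le\prod_i(d_i!)^{1/d_i}\le(e\sqrt n)^8\prod_i\frac{d_i'}e.$$
On $[-1,1]$ we have $e^{t-t^2/4}\ge\max(1+t,\,e^{-5/4})$, and $e^{-5/4}>1/4$. Thus $2d_i'/n\le\exp(u_i-u_i^2/4)$ for large $n$. Using $\sum_iu_i=0$ and $(n/e)^n\le n!$, we get
$$\Phi(K)\le e^8n^5e^{-\|u\|^2/4}\le e^8/n.$$

*Case 2: $\|u\|^2<24\log n$.* A few row or column sums of $J/n+X$ may be close to zero, so we enlarge those rows and columns before scaling. Put
$$U_-=\{i:u_i<-\tfrac12\},\qquad U_+=\{i:u_i>\tfrac12\},\qquad N=|U_-|+|U_+|\le4\|u\|^2,$$
and define
$$E=\frac1{50n}\big(\mathbf 1_{U_-}\mathbf 1^\top+\mathbf 1\mathbf 1_{U_+}^\top\big),\qquad B=J/n+X+E.$$
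The row and column sums of $B$ are $\alpha=\mathbf 1+u+E\mathbf 1$ and $\beta=\mathbf 1-u+E^\top\mathbf 1$. All of them lie in $[1/50,\,2.04]$. Moreover, $\|E\|_F=o(1)$, $|E|_1=N/50$, $\operatorname{tr}E=N/(50n)$, and
$$\|E\mathbf 1\|,\ \|E^\top\mathbf 1\|\le\sqrt N/25\le0.08\|u\|.$$
So $\rho\le3\|u\|$, and Lemma 4 applies with $L=50$ and $\theta=0.7$.

Since $\log(1+t)\le t-t^2/5$ on $(-1,1.1]$, part 2 of that lemma gives
$$\log\kappa\le\frac N{50}-\frac15\|\alpha-\mathbf 1\|^2\le\Big(0.08-\frac{0.92^2}5\Big)\|u\|^2\le-\frac{\|u\|^2}{12}.$$
Let $H=D-J/n$, so that $H-X=(D-B)+E$. By part 1 of Lemma 4 and by Lemma 9,
$$\log\Gamma(H)\le\log\Gamma(X)+\frac{C\|u\|}{\sqrt n}\le\log\Gamma(X)+\frac{\|u\|^2}{24}+O(1/n).$$
Finally, $0\le J+K\le nB$ entrywise. Proposition 2 gives
$$\Phi(K)\le\kappa\,\frac{\operatorname{hc}(nD)}{(n-1)!}=\kappa\{\Gamma(H)+O(1/n)\}\le e^{-\|u\|^2/24}\,\Gamma(X)+C/n.\qquad∎$$

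**Proof of Lemma 8.** Fix $x$. Put $h=(XK_x)^*$, $\psi(a)=(\mathcal T1)(a)=1-a$ and $\varphi=\mathcal T^31$. Let $F(a)=\int_0^a(\psi-h)$. Then $F(a)\le a$, and (9) with $k=1$ shows that $F\ge0$.

By (9) with $k=3$, $\langle K_x,Q^2K_x\rangle\le\langle\varphi,h\rangle$. Also $\tau_3=\langle\varphi,\psi\rangle$, $\varphi(1)=0$ and $-\varphi'(a)=a-a^2/2$. Integration by parts gives
$$\epsilon_x:=\tau_3-\langle K_x,Q^2K_x\rangle\ge\langle\varphi,\psi-h\rangle\ge\frac12\int_0^1aF(a)\,da.$$
Consequently, splitting the integral below at $a=t$,
$$\frac13-\langle K_x,QK_x\rangle=\|\psi\|_{L^2}^2-\|h\|_{L^2}^2\le2\langle\psi,\psi-h\rangle=2\int_0^1F\le t^2+\frac{4\epsilon_x}t.$$
Integrate over $x$ and use the equality in (10). ∎

## B Technical Lemmas

**Lemma 9.** Under Assumption 1, every product of $\ell\ge1$ factors from $\{H,H^\top\}$ has entries of absolute value at most $L_1\theta^\ell/n$. If $H'$ also satisfies Assumption 1, then
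$$\Big|\log\frac{\Delta(H)}{\Delta(H')}\Big|\le\frac Cn|H-H'|_1,\qquad\Big|\log\frac{\Gamma(H)}{\Gamma(H')}\Big|\le|\operatorname{tr}(H-H')|+\frac Cn|H-H'|_1.$$
In particular, $\Delta$ and $\Gamma$ are bounded away from $0$ and $\infty$.

*Proof.* The case $\ell=1$ is immediate. For $\ell\ge2$, an entry is at most $(L/\sqrt n)^2\theta^{\ell-2}$, because every row and column of $H$ has norm at most $L/\sqrt n$.

It follows from the Neumann series that $(I-H^\top H)^{-1}H^\top$ and $(I-H)^{-1}-I$ have entries $O(1/n)$. The derivatives of $\log\Delta$ and $\log\det(I-H)$ in a direction $M$ are $\operatorname{tr}\{(I-H^\top H)^{-1}H^\top M\}$ and $-\operatorname{tr}\{(I-H)^{-1}M\}$. Assumption 1 defines a convex set, so we may integrate along the segment from $H'$ to $H$. The last assertion is the case $H'=0$. ∎

**Lemma 10 (Möbius inversion; Stanley, 2011, Chapter 3).** For any $i_1,\dots,i_r$,
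$$1\{i_1,\dots,i_r\text{ are distinct}\}=\sum_\pi\mu(\pi)\,1\{a\mapsto i_a\text{ is constant on each block of }\pi\},$$
where the sum runs over all partitions of $[r]$.

**Lemma 11 (Brègman, 1973).** A square $0$–$1$ matrix with row sums $d_i\ge1$ has permanent at most $\prod_i(d_i!)^{1/d_i}$.
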